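\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsthm,amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fF}{\mathfrak F}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\norm}{\operatorname{N}}
\newcommand{\tr}{\operatorname{tr}}
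\newcommand{\ord}{\operatorname{ord}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PGL}{\operatorname{PGL}}

\begin{document}

\title[Torus packets on odd orthogonal groups]{Torus packets on odd orthogonal groups and integral skew-symmetric matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11E57, 11H55, 11N36, 37A44}

\begin{abstract}
We prove an analogue of Duke's theorem for the orthogonal group of a rational quadratic form in $2n+1\ge 7$ variables. It concerns packets of torus orbits attached to maximal orders of generic number fields of degree $2n$ that split at a fixed place. These packets become equidistributed if and only if the length of the lattice vector fixed by the torus tends to infinity. For compact diagonal orbits on $\SO_{n+1,n}(\Z)\bs\SO_{n+1,n}(\R)$ the splitting condition is automatic. For a sum of squares we obtain the existence and the equidistribution of integral skew-symmetric matrices with a given characteristic polynomial.
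\end{abstract}

\maketitle

\section{Introduction}\label{sect:1}

In his book \cite{Li} Linnik showed that the primitive solutions of $x^2+y^2+z^2=d$ become equidistributed on the sphere, provided that $-d$ is a non-zero square modulo a fixed odd prime. Duke \cite{Du} removed this condition and proved the corresponding result for closed geodesics on the modular surface. Both theorems are statements about maximal tori in the orthogonal group of a ternary form. We consider the same problem for forms in $2n+1$ variables, where $n\ge3$.

Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV1,ELMV2} grouped the periodic orbits of maximal tori in a semisimple group into packets and raised the problem of their equidistribution. They solved it for $\PGL_3$ when the tori split at a fixed place. The recent preprints \cite{O1,O2,O3} treat $\PGL_n$ for totally real fields of prime degree, and for totally real quartic and sextic fields without intermediate fields. There are also results for products of forms of $\PGL_2$ \cite{Kh,AEW}, and for translates of a fixed rational torus \cite{BO}. We know of no earlier result for a group of type $B_n$ with $n\ge 3$ in which the field varies.

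Let $P\in\Z[x]$ be monic of degree $n\ge3$. We call $P$ \emph{admissible} if $\Z[x]/(P(x^2))$ is the ring of integers of a field $E$ without quadratic subfields, and if $F=\Q(x^2)\subset E$ has no subfields other than $\Q$ and $F$. A positive proportion of all $P$ are admissible, see Remark \ref{rem:many}.

Let $L$ be the unimodular lattice of signature $(n+1,n)$, let $G$ be its special orthogonal group, and let $H\cong(\R^\times)^n$ be the diagonal subgroup of $G(\R)$. Suppose that $P$ is admissible with positive real roots. Then there are skew-adjoint endomorphisms $X$ of $L$ with characteristic polynomial $xP(x^2)$. Let $T$ be the centralizer of such an $X$, and choose $g\in G(\R)$ with $g^{-1}T(\R)g=H$. The image of $T(\Q)\bs T(\A)g$ in
\[
G(\Q)\bs G(\A)/G(\hat\Z)=\SO(L)\bs G(\R)
\]
is a finite union of compact $H$-orbits of equal volume, called the \emph{packet} of $X$.

\begin{theorem}\label{thm:split}
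Let $n\ge3$. Let $X_i$ be skew-adjoint endomorphisms of $L$ with characteristic polynomials $xP_i(x^2)$, where the $P_i$ are admissible with positive real roots. The packets of the $X_i$ become equidistributed in $\SO(L)\bs G(\R)$, with no escape of mass, if and only if $|P_i(0)|\to\infty$.
\end{theorem}

A solution of $x^2+y^2+z^2=d$ is the same as a skew-symmetric $3\times3$ matrix with characteristic polynomial $x(x^2+d)$. Accordingly, let $\mathcal S(P)$ be the set of integral skew-symmetric matrices of size $2n+1$ with characteristic polynomial $xP(x^2)$. If the roots of $P$ are negative and distinct, the real matrices of this kind form the flag manifold $\SO(2n+1)/\SO(2)^n$.

\begin{theorem}\label{thm:skew}
Fix $n\ge3$ and a prime $p$. Let $P$ run through admissible polynomials with negative real roots such that $P(x^2)$ has $2n$ distinct roots modulo $p$.
\begin{enumerate}
\item[(i)] If $P(0)$ is large enough in terms of $n$ and $p$, then $\mathcal S(P)$ is not empty.
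\item[(ii)] As $P(0)\to\infty$, the sets $\mathcal S(P)$ become equidistributed in $\SO(2n+1)/\SO(2)^n$.
\end{enumerate}
\end{theorem}

Both results are deduced in Section \ref{sect:6} from an adelic statement for forms of any signature, Theorem \ref{thm:main}.

The proof runs as follows. We average over a packet the number of lattice vectors of a \emph{fixed} norm $m$ in a small set. In Section \ref{sect:3} this average is unfolded into a sum of ideal counting functions over the $t\in\Z$ and $\nu\in F$ with $\tr\nu=m\mp t^2/d$. Sums of this shape occur as Fourier coefficients of diagonal restrictions of Hilbert Eisenstein series, and they govern the CM values of automorphic Green functions \cite{GZ,BY,BKY}. We need no asymptotic formula for them. In Section \ref{sect:4} we prove an upper bound of the correct order of magnitude by the method of Erd\H os and Shiu \cite{Sh}, see also \cite{NT}. It shows that under a limit measure the vectors of norm $m$ cannot concentrate on a null set of their quadric. This gives positive entropy. It also excludes the intermediate subgroups, since each of them preserves a second quadratic form. Measure rigidity then completes the proof in Section \ref{sect:5}.

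The plan of testing against sums over lattice vectors and then applying measure rigidity is that of \cite{ELMV2}. Sieve bounds were used to exclude intermediate measures by Khayutin \cite{Kh}. A positive sieve combined with estimates for Hecke $L$-functions near $s=1$ also appears in \cite{HKS}. Section \ref{sect:7} lists the cases that we do not cover.

\section{Zeta functions and invariant measures}\label{sect:2}

This section recalls two known facts. For a number field $K$ we write $D_K$ for the absolute value of its discriminant and $\partial_K$ for its different.

\begin{lemma}\label{lem:L}
Let $E$ be a field of degree $2n$ without quadratic subfields, let $E/F$ be quadratic, and let $\chi$ be the associated character. Let $Z$ be large with $D_E\ll Z^2$, and fix $\eta>0$. Then
\[
L(1,\chi)\asymp_{n,\eta}\exp\Big(\sum_{\norm\fp\le Z^\eta}\frac{\chi(\fp)}{\norm\fp}\Big).
\]
In particular $L(1,\chi)\gg(\log Z)^{-n}$.
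\end{lemma}

\begin{proof}
Let $K$ be $E$ or $F$. Since $K$ has no quadratic subfield, Lemmas 3 and 8 of \cite{St} show that all zeros $\rho$ of $\zeta_K$ satisfy $|1-\rho|\gg1/\log Z$. Put $s_0=1+1/\log Z$. For $1<s\le s_0$ the Hadamard factorization gives
\[
\frac{\zeta_K'}{\zeta_K}(s)+\frac1{s-1}=\sum_\rho\Re\frac1{s-\rho}+O(\log Z),
\]
where $\rho$ runs through the non-trivial zeros. The terms of the sum are positive, and at $s=s_0$ the sum is $O(\log Z)$. Since $|s-\rho|\gg|s_0-\rho|$, it is $O(\log Z)$ on the whole interval. By integration, the residue of $\zeta_K$ is $\asymp\zeta_K(s_0)/\log Z$. Hence $L(1,\chi)\asymp L(s_0,\chi)$, and the claim follows from the Euler product and Mertens' estimates.
\end{proof}

Let $G$ be an absolutely almost simple group over $\Q$ of rank at least $2$ which splits at a place $v$. Let $A\subset G(\Q_v)$ be the group of points of a split maximal torus, and let $G(\Q_v)^+$ be the subgroup generated by the unipotent elements. Put $\Sigma=\{\infty,v\}$. We call $h\in G(\Q_v)$ \emph{degenerate} if $hAh^{-1}$ is contained in a connected reductive $\Q$-subgroup $G'\ne G$.

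\begin{theorem}[Einsiedler and Lindenstrauss]\label{thm:EL}
Let $\Gamma\subset G(\Q)$ be a $\Sigma$-arithmetic group, and let $\mu$ be an $A$-invariant ergodic probability measure on $\Gamma\bs G(\Q_\Sigma)$. Then one of the following holds:
\begin{enumerate}
\item[(i)] $\mu$ is carried by points $\Gamma h$ with $h_v$ degenerate;
\item[(ii)] every element of $A$ has entropy zero;
\item[(iii)] $\mu$ is invariant under $G(\Q_v)^+$.
\end{enumerate}
\end{theorem}

This is the case of \cite[Theorem 1.1]{EL} in which $G$ is almost simple. That theorem attaches to $\mu$ a reductive $\Q$-subgroup, a translated orbit of which supports $\mu$ and is preserved by a subgroup of finite index in $A$. If this $\Q$-subgroup is proper, we have (i). Otherwise $G$ is a single factor in the decomposition given there. It is neither a torus nor a factor of rank one, and the two remaining types give (ii) and (iii).

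\section{Maximal tori and their packets}\label{sect:3}

Let $V$ be a non-degenerate quadratic space over $\Q$ of dimension $2n+1\ge7$, with bilinear form $(\cdot,\cdot)$ and $Q(x)=(x,x)$. Put $G=\SO(V)$. We fix the following data:
\begin{itemize}
\item an integral lattice $L\subset V$, of index $\delta$ in its dual;
\item the group $H$ of real points of a maximal torus of $G_\R$;
\item a place $v$ at which $G$ splits, and a group $A$ as in Section \ref{sect:2}, with $A=H$ if $v=\infty$.
\end{itemize}
Let $S$ consist of the primes dividing $2\delta$, together with $v$ if $v$ is finite. Implied constants may depend on these data, on the integer $m$ below, and on fixed bounded sets containing the supports of our test functions.

A maximal torus $T\subset G$ over $\Q$ fixes a unique line of $V$. Let $W$ be its orthogonal complement. The commutant $E$ of $T$ in $\operatorname{End}(W)$ is an \'etale algebra of degree $2n$, stable under the adjoint involution $x\mapsto\bar x$. Let $F$ be the fixed algebra. Then $T$ is the group of elements of $E$ of relative norm one. We may identify $W$ with $E$, so that $(x,y)=\tr_{E/\Q}(\alpha x\bar y)$ for some $\alpha\in F^\times$. We write $\tr=\tr_{F/\Q}$ and
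\[
\nu(w)=2\alpha w\bar w\qquad(w\in W).
\]
This element is characterized by $\tr(\kappa\,\nu(w))=(\kappa w,w)$ for $\kappa\in F$.

For $g\in G(\A)$ let $M=V\cap g_f\hat L$, a lattice in the genus of $L$. Let $e$ be a primitive vector of $M$ fixed by $T$, and put
\[
d=|Q(e)|,\qquad Z=d\,D_F.
\]

\begin{definition}\label{def:adm}
The pair $(T,g)$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] $E$ is a field without quadratic subfields, and the only subfields of $F$ are $\Q$ and $F$;
\item[(b)] $\fa=M\cap W$ is an $\calO_E$-module;
\item[(c)] $g_\infty^{-1}T(\R)g_\infty=H$ and $g_v^{-1}T(\Q_v)g_v=A$.
\end{enumerate}
We write $\mu_{T,g}$ for the natural probability measure on the compact subset $T(\Q)\bs T(\A)g$ of $G(\Q)\bs G(\A)$.
\end{definition}

From now on $(T,g)$ is admissible and $Z$ is large. By (c), conjugation by $g_\infty$ identifies $F_\R=F\otimes\R$ with an algebra depending only on $H$. We fix a norm on it.

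\begin{lemma}\label{lem:structure}
Let $\ff$ be the product of the primes of $F$ outside $S$ that ramify in $E$, and let $d_0=\norm\ff$.
\begin{enumerate}
\item[(i)] The integer $d_0$ is square-free, and $\calO_F/\ff=\Z/d_0\Z$.
\item[(ii)] The ideal $\fb=\alpha\partial_F\norm_{E/F}(\fa)$ is supported above $S$ and has bounded valuations.
\item[(iii)] The quotient $d/d_0$ is a bounded integer composed of primes in $S$, and $D_E\asymp dD_F^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The dual of $\fa$ in $W$ is $\fa^\vee=\fF^{-1}\fa$, where $\fF=\partial_{E/F}\fb$ is an integral ideal of $E$. The lattices $\fa^\vee$ and $\Z e/d$ are the orthogonal projections of $M^\vee$. So $M/(\fa\oplus\Z e)$ embeds both into $\Z/d\Z$ and into $\fa^\vee/\fa\cong\calO_E/\fF$, each time with index dividing $\delta$.

If $\fp^j\calO_E$ divides $\fF$, it follows that $(\calO_F/\fp^j)^2$ has a cyclic subgroup of index dividing $\delta$. Thus $\norm\fp^j$ divides $\delta$. The valuations of $\partial_{E/F}$ are bounded, and they are at most $1$ at odd primes. This proves (ii).

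Outside $S$, the ideal $\fF$ is therefore the product of the primes of $E$ above $\ff$. As $\calO_E/\fF$ is cyclic outside $S$, we get (i). Comparing orders gives (iii).
\end{proof}

The values of $\nu$ on $\fa^\vee$ lie in $2\partial_F^{-1}\fb^{-1}\norm_{E/F}(\partial_{E/F})^{-1}$. By the lemma there is a fixed positive integer $c$, composed of primes in $S$ and divisible by $d/d_0$, such that this ideal is contained in
\[
\Lambda=c^{-1}\partial_F^{-1}\ff^{-1}.
\]
The two ideals agree outside $S$.

For $0\ne\nu\in\Lambda$ let $\fn(\nu)$ be the part of the ideal $\nu\Lambda^{-1}$ prime to $\ff$. Write its norm as $N(\nu)=\prod_pp^{j_p(\nu)}$. With $\chi$ the character of $E/F$, put
\[
r_p(\nu)=\begin{cases}
\sum_{\fc\mid(\fn(\nu),p^\infty)}\chi(\fc),&p\notin S,\\
(j_p(\nu)+1)^n,&p\in S,
\end{cases}
\qquad r(\nu)=\prod_pr_p(\nu).
\]
Then $0\le r_p\le(j_p+1)^n$, and $r_p=1$ if $j_p=0$.

For $p\mid d_0$ let $\fp$ be the prime of $\ff$ above $p$. We put $\rho_p(\nu)=0$ if $\ord_\fp(\nu\Lambda^{-1})=1$ and $\nu/2\alpha$ is not a local norm at $\fp$. Otherwise we put $\rho_p(\nu)=2$. This depends only on $\nu$ modulo $\fp^2\Lambda$. For $k\mid d_0$ let $\rho_k=\prod_{p\mid k}\rho_p$, and for $t\in\Z$ let
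\[
I(t,\nu)=r(\nu)\,\rho_{(t,d_0)}(\nu).
\]

Every $\xi\in V$ can be written as $\xi=te/Q(e)+w$ with $t=(\xi,e)$ and $w\in W$. We call $(t,\nu)=(t,\nu(w))$ the \emph{invariants} of $\xi$, and we use the same term for adelic vectors. The equation $Q(\xi)=m$ reads
\begin{equation}\label{eq:trace}
\tr\nu=m-t^2/Q(e).
\end{equation}
For $m\in\Z$ and a bounded Borel set $\Omega\subset V(\R)\times\hat L$ put
\[
Y_m(\Omega)=\{G(\Q)h;\ h^{-1}\xi\in\Omega\text{ for some non-zero $\xi\in V$ with }Q(\xi)=m\}.
\]
A vector of $V(\R)$ or $V(\Q_v)$ is \emph{regular} if it has a non-zero component in each weight space of non-zero weight for $H$ or $A$, respectively. We call $\Omega$ regular if all vectors in its closure are regular at $\infty$ and at $v$.

\begin{proposition}\label{prop:unfold}
Suppose that $m=0$ or that $\Omega$ is regular. Then
\[
\mu_{T,g}(Y_m(\Omega))\ll\frac1{L(1,\chi)Z^{1/2}}\sum_{(t,\nu)}I(t,\nu)\prod_{\sigma:F\to\mathbb C}\big(1+\big|\log|\sigma\nu|\big|\big).
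\]
The sum is over the pairs $t\in\Z$, $0\ne\nu\in\Lambda$ that satisfy \eqref{eq:trace} and are the invariants of a vector in $g\Omega$.
\end{proposition}

\begin{proof}
We give $T(\R)$ a fixed Haar measure of $H$. On $T(\A_f)$ we give the subgroup $U=\{x/\bar x;\ x\in\hat\calO_E^\times\}$ volume one. By Hilbert's Theorem 90, the group $T(\Q)\bs T(\A)$ is the quotient of the idele class group of $E$ by that of $F$. The class number formula and Lemma \ref{lem:structure} show that its volume is
\[
\asymp L(1,\chi)(D_E/D_F)^{1/2}\asymp L(1,\chi)Z^{1/2}.
\]

By our hypothesis no multiple of $e$ contributes to $Y_m(\Omega)$ on the packet. On the other vectors $T(\Q)$ acts freely, and an orbit is determined by its invariants. We bound the indicator function of $Y_m(\Omega)$ by the number of contributing $\xi$ and unfold. It remains to estimate the volume of $\{u\in T(\A);\ u\xi\in g\Omega\}$ for one $\xi$ in each orbit.

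At an infinite place $\sigma$ of $F$ the torus is either compact or isomorphic to $F_\sigma^\times$. In both cases the local volume is $O(1+|\log|\sigma\nu||)$.

At the finite places we need $u\xi\in\hat M$. This forces $t\in\Z$ and $uw\in\hat\fa^\vee$, hence $\nu\in\Lambda$. Let $j=\ord_\fp(\nu\Lambda^{-1})$. The condition $uw\in\fa_\fp^\vee$ has volume at most $j+1$, $1$ or $2$, according as $\fp$ is split, inert or ramified. Moreover $\nu/2\alpha$ is a norm, so $j$ is even at the inert primes outside $S$. This accounts for $r(\nu)$, and for the factors $\rho_p(\nu)$ with $p\mid(t,d_0)$.

Finally let $p\mid d_0$ and $p\nmid t$. The lattice $M_p$ is the graph of an isomorphism $\Z/p\Z\to\fa_p^\vee/\fa_p$. So $u\xi\in M_p$ prescribes a non-zero class of $uw$ in $\fa_p^\vee/\fa_p$. The two cosets of $U$ at the ramified prime act on this group by $1$ and $-1$. Only one of them contributes, and the factor $2$ can be replaced by $1$.
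\end{proof}

\section{Sums over elements of given trace}\label{sect:4}

For a fractional ideal $\fc$ of $F$ and $a\in\Q^\times$ we have
\begin{equation}\label{eq:content}
\tr(\fc\partial_F^{-1})\subset a\Z\quad\Longleftrightarrow\quad\fc\subset a\calO_F.
\end{equation}
Put $\Lambda'=c^{-1}\partial_F^{-1}$. Then $\tr\Lambda'=c^{-1}\Z$ and $\tr\Lambda=(cd_0)^{-1}\Z$. Since $[\Lambda:\Lambda']=d_0$, the two lattices have the same sublattice $\Lambda_0$ of elements of trace zero. Its covolume in the hyperplane $F_\R^0=\ker(\tr)$ is $\asymp D_F^{-1/2}$.

Choose $\nu_0\in\Lambda'$ of trace $m$ and $\beta\in\Lambda$ of trace $-1/Q(e)$. The solutions of \eqref{eq:trace} in $\Z\times\Lambda$ are
\[
\nu=\nu_t+\lambda,\qquad\nu_t=\nu_0+t^2\beta,\qquad(t,\lambda)\in\Z\times\Lambda_0.
\]
For fixed $t$ we write $\PP_t$ and $\EE_t$ for probability and expectation when $\lambda$ is Haar distributed in $\Lambda_0\otimes\hat\Z$. The functions $j_p$, $r_p$, $\rho_p$ are defined on the completion by the same formulas. Those belonging to different primes are independent.

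\begin{lemma}\label{lem:local}
Uniformly in $t$ we have:
\begin{enumerate}
\item[(i)] $\PP_t(j_p\ge1)\le n/p$, and $\PP_t(j_p=j)\le(j+1)^np^{-\lceil2j/3\rceil}$.
\item[(ii)] $\EE_t(r_p)=1+\sum_{\norm\fp=p}\chi(\fp)/p+O(p^{-2})$.
\item[(iii)] If $p\mid(t,d_0)$, then $\EE_t(\rho_p)=1+1/p$ and $\EE_t(\rho_pr_p)=1+O(1/p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fc$ be an integral ideal, and let $a$ be the largest rational integer dividing it. By \eqref{eq:content}, the image of $\Lambda_0$ in $\Lambda'/\fc\Lambda'$ has index $a$. If $\fc$ is prime to $\ff$, we get
\[
\PP_t(\fc\mid\fn(\nu))\le a/\norm\fc,
\]
with equality when $a=1$. If $\norm\fc=p^j$, then $a\le p^{\lfloor j/n\rfloor}\le p^{\lfloor j/3\rfloor}$, and there are at most $(j+1)^n$ such ideals. This gives (i).

By (i) the event $j_p\ge2$ contributes $O(p^{-2})$ to $\EE_t(r_p)$. Let $p\notin S$ and $\norm\fp=p$ with $\fp\nmid\ff$. The $p$-part of $\fn(\nu)$ equals $\fp$ with probability $1/p+O(p^{-2})$, and then $r_p=1+\chi(\fp)$. This proves (ii), the primes in $S$ being absorbed by the error term.

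In (iii), the element $\nu$ is uniformly distributed in $\Lambda'/\fp\Lambda'\cong\fp\Lambda/\fp^2\Lambda$, where $\fp$ is the prime of $\ff$ above $p$. The norm condition holds for half of the $p-1$ non-zero classes. This gives the first formula, and the second follows from it and (i).
\end{proof}

The next lemma replaces $r$ by a function of small period whose mean has the same order of magnitude.

\begin{lemma}\label{lem:major}
Fix $0<\eta<1$ and put $y=Z^\eta$. For large $Z$ there is a function $R\ge0$ on $\Lambda$ with the following properties:
\begin{enumerate}
\item[(i)] $r(\nu)\le R(\nu)$ if $\nu\ne0$ and $N(\nu)\le Z^2$.
\item[(ii)] $R$ is a sum of at most $y^3$ functions. Each is bounded by $y^2$ and is periodic modulo $q\Lambda$ for some integer $q\le y^3$.
\item[(iii)] If $k=(t,d_0)\le y$, then $\EE_t(\rho_kR)\ll_\eta L(1,\chi)\prod_{p\mid k}(1+C/p)$, where $C$ is a constant.
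\end{enumerate}
\end{lemma}

\begin{proof}
We use the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}. For each $s\ge1$ it provides weights $\theta_l^{(s)}$, bounded by $1$ and supported on square-free $l\le y$ with prime factors at most $y^{1/(s+1)}$. They satisfy $\theta_1^{(s)}=1$ and $\sum_{l\mid b}\theta^{(s)}_l\ge0$ for all $b$. For every multiplicative $\vartheta$ with $0\le\vartheta(p)\le\min(2n/p,1/2)$ one has
\begin{equation}\label{eq:fund}
\sum_l\theta^{(s)}_l\vartheta(l)\ll\prod_{p\le y^{1/(s+1)}}(1-\vartheta(p)).
\end{equation}

Put $C_1=2^{4n/\eta}$, choose a constant $K$ with $e^{K/2}\ge2C_1$, and let $s_1=(\log y)/10K$. Let $\mathcal A_1$ be the set of positive integers $a\le y$. For $s\ge2$ let $\mathcal A_s$ be the set of $a\in(y^{1/2},y]$ whose prime factors are at most $y^{1/s}$. Put
\[
F_a=\prod_{p^j\|a}r_p\cdot1_{j_p=j},
\]
a function of period $a^2$. Let $c_1=e^{-10K}/2$, and let $j(p)$ be the least $j\ge2$ with $p^j\ge y^{c_1}$. We define
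\[
R=\sum_{1\le s\le s_1}C_1^s\sum_{a\in\mathcal A_s}F_a\sideset{}{'}\sum_{l\mid N(\nu)}\theta^{(s)}_l\ +\ y^{c_1/10}\sum_{p\le y^{1/2}}1_{j_p\ge j(p)}.
\]
The dash restricts the sum to those $l$ that are prime to $a$ and to all primes $p\le4n$. Clearly $R\ge0$, and (ii) holds because $C_1^{s_1}\le y$ and $F_a\ll_\eps a^\eps$.

To prove (i), order the prime powers exactly dividing $N(\nu)$ by the size of the prime. Write $N(\nu)=ab$, where $a$ is the longest initial product not exceeding $y$. Let $p'$ be the least prime factor of $b$, with $p'=\infty$ if $b=1$. If $p'>y^{1/2}$, put $s=1$. Otherwise define $s\ge2$ by $y^{1/(s+1)}<p'\le y^{1/s}$. Counted with multiplicity, $b$ has at most $2(s+1)/\eta$ prime factors. Hence $r(\nu)\le C_1^sF_a(\nu)$, and the dashed sum for $(s,a)$ equals $1$. This proves (i) unless $s\ge2$ and either $a\le y^{1/2}$ or $s>s_1$.

If $a\le y^{1/2}$, the power of $p'$ in $N(\nu)$ exceeds $y^{1/2}\ge p'$. If $a>y^{1/2}$ and $s>s_1$, all prime factors of $a$ are less than $e^{10K}$, so one of its prime powers exceeds $y^{c_1}$. In both cases $j_p\ge j(p)$ for some $p\le y^{1/2}$. Since $r(\nu)\le y^{c_1/10}$ by the divisor bound, (i) holds again.

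We turn to (iii). By Lemma \ref{lem:local}, $\PP_t(j_p\ge j(p))\ll\min(p^{-2},y^{-c_1/2})$. The sum of these bounds is $O(y^{-c_1/4})$. As $\rho_k\le y^{c_1/10}$, the last term of $R$ contributes $O(y^{-c_1/20})$. This is acceptable by Lemma \ref{lem:L}.

For the other terms, let $\EE'$ and $\PP'$ refer to the probability measure with density $\rho_k/\EE_t(\rho_k)$. It is still a product measure. Put $\vartheta(p)=\PP'(j_p\ge1)\le2n/p$ for $p>4n$, and $\vartheta(p)=0$ otherwise. Define a multiplicative function $f$ by
\[
f(p^j)=\frac{\EE'(r_p1_{j_p=j})}{1-\vartheta(p)}\ll(j+1)^{2n}p^{-\lceil2j/3\rceil}.
\]
Independence, \eqref{eq:fund} and Mertens' estimate give
\[
\EE'\Big(F_a\sideset{}{'}\sum_{l\mid N(\nu)}\theta_l^{(s)}\Big)\ll(s+1)^{2n}f(a)\prod_{p\le y}(1-\vartheta(p)).
\]
For $2\le s\le s_1$ we apply Rankin's trick with the exponent $\sigma=Ks/\log y\le1/10$. Since $\sum_{p\le y^{1/s}}(p^\sigma-1)/p\ll_K1$, and since the terms with $j\ge2$ have a convergent sum over $p$, we find
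\[
\sum_{a\in\mathcal A_s}f(a)\le y^{-\sigma/2}\prod_{p\le y^{1/s}}\sum_{j\ge0}f(p^j)p^{j\sigma}\ll_Ke^{-Ks/2}\prod_{p\le y}\sum_{j\ge0}f(p^j).
\]
The final bound is trivial for $s=1$. By the choice of $K$ the sum over $s$ converges. For $p>4n$ we have $(1-\vartheta(p))\sum_jf(p^j)=\EE'(r_p)$. So these terms contribute
\[
\ll\EE_t(\rho_k)\prod_{4n<p\le y}\EE'(r_p).
\]
Lemmas \ref{lem:local} and \ref{lem:L} now give (iii).
\end{proof}

\begin{remark}\label{rem:omit}
If $v$ is finite, the lemma and its proof remain valid when $j_v$ is replaced by $0$ and $r_v$ by $1$. The function $R$ then does not depend on the $v$-adic component of $\nu$.
\end{remark}

We next show that the pairs $(t,\lambda)$ are well distributed in residue classes. Let $\Phi$ be a smooth function on $\R\times F_\R$ with support in a fixed bounded set. Let $\|\Phi\|$ be its $C^n$-norm, and put
\[
\Phi^\circ(t)=\int_{F_\R^0}\Phi(t/\sqrt d,\nu_t+x)\,dx,\qquad\eta_0=\frac1{20n^2}.
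\]

\begin{lemma}\label{lem:poisson}
Let $k\mid d_0$ and $q\le Z^{\eta_0}$. Let $\psi$ be a function on $\Z\times\Lambda_0$ which is periodic modulo $q$ and bounded by $1$. Then
\[
\sum_{(t,d_0)=k}\Big(\sum_{\lambda\in\Lambda_0}\Phi(t/\sqrt d,\nu_t+\lambda)\psi(t,\lambda)-\frac{\Phi^\circ(t)\,\EE_t(\psi)}{\operatorname{covol}(\Lambda_0)}\Big)\ll q^n\|\Phi\|Z^{1/2-\eta_0}.
\]
\end{lemma}

\begin{proof}
We apply Poisson summation in $\lambda$. The dual of $\partial_F^{-1}\cap F_\R^0$ is the projection of $\calO_F$ to $F_\R^0$. So all frequencies have the form $c\kappa/nq$ with $\kappa\in\calO_F$ of trace zero. The frequency $0$ gives the subtracted term. Up to a factor $O(D_F^{1/2})$, a non-zero $\kappa$ contributes
\begin{equation}\label{eq:freq}
\sum_{(t,d_0)=k}\hat\psi_\kappa(t)\,\hat\Phi_\kappa(t/\sqrt d)\exp(2\pi i\gamma t^2),\qquad\gamma=\frac{c\tr(\kappa\beta)}{nq}.
\end{equation}
Here $\hat\psi_\kappa$ is periodic modulo $q$ and bounded by $1$. The function $\hat\Phi_\kappa(s)$ is the Fourier transform of $x\mapsto\Phi(s,(m\mp s^2)/n+x)$ at $c\kappa/nq$. It is $O(\|\Phi\|(q/\|\kappa\|)^n)$, and its $C^1$-norm is $O(\|\Phi\|)$.

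A non-zero $\kappa$ of trace zero is irrational, so it generates $F$. The discriminant of $\Z[\kappa]$ is at least $D_F$, whence
\begin{equation}\label{eq:min}
\|\kappa\|\gg D_F^{1/n(n-1)}.
\end{equation}
In particular there are $O(B^{n-1})$ such $\kappa$ with $\|\kappa\|\le B$. Thus the terms with $\|\kappa\|>Z^{\eta_0}$ contribute $O(q^n\|\Phi\|Z^{1/2-\eta_0})$.

Suppose that $0<\|\kappa\|\le Z^{\eta_0}$. Then \eqref{eq:min} implies $d\ge Z^{1/2}$. We claim that there are no integers $l,h$ with
\begin{equation}\label{eq:dio}
1\le l\le d^{1/2n},\qquad|l\gamma-h|\le d^{1/2n-1}.
\end{equation}
The number $u=cd_0\tr(\kappa\beta)$ is an integer. Choose $b\in\Z$ with $\kappa\equiv b\pmod\ff$. As $c\beta\ff\subset\partial_F^{-1}$, we have $u\equiv c_2b\pmod{d_0}$, where $c_2=-cd_0/Q(e)$ is a bounded non-zero integer. Hence $u\equiv c_2\kappa\pmod\ff$. If \eqref{eq:dio} holds, then $u'=lu-hnqd_0$ satisfies $|u'|\le nqd^{1/2n}$. So $lc_2\kappa-u'$ is a non-zero element of $\ff$ whose norm is $O(Z^{n\eta_0}d^{1/2})=o(d_0)$. This is impossible, and the claim follows.

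By Dirichlet's theorem, $\gamma$ therefore lies within $l^{-2}$ of a reduced fraction with denominator $d^{1/2n}<l\le d^{1-1/2n}$. Weyl's inequality \cite[Lemma 2.4]{Va} gives
\[
\sum_{t\in J}\exp(2\pi i(\gamma t^2+\gamma't))\ll d^{1/2-1/5n}
\]
for all real $\gamma'$ and all intervals $J$ of length $O(\sqrt d)$. By M\"obius inversion and finite Fourier expansion, $1_{(t,d_0)=k}\,\hat\psi_\kappa(t)$ is a combination of linear phases whose coefficients have absolute sum $O_\eps(qZ^\eps)$. Partial summation bounds \eqref{eq:freq} by $O_\eps(qZ^\eps\|\Phi\|d^{1/2}Z^{-1/10n})$. We sum this over $O(Z^{(n-1)\eta_0})$ frequencies and use $n\eta_0<1/10n$.
\end{proof}

\begin{proposition}\label{prop:sieve}
There is a constant $\eta_1>0$ with the following property. Let $\Phi\ge0$ be as above, supported in $J\times F_\R$ for an interval $J$, and suppose that $\Phi^\circ\le\omega$. Then, for large $Z$,
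\[
\frac1{L(1,\chi)Z^{1/2}}\sum_{\substack{(t,\lambda)\\\nu\ne0}}\Phi(t/\sqrt d,\nu)\,I(t,\nu)\ll\big(|J|+d^{-1/4}\big)\omega+\|\Phi\|Z^{-\eta_1}.
\]
Suppose next that $v$ is finite and that $q_0$ is a power of $v$. Restrict $(t,\lambda)$ to one class modulo $q_0$, and omit the factor $r_v$ from $I$. If $Z$ is large in terms of $q_0$, the first term on the right can be replaced by $(|J|/q_0+d^{-1/4})\,\omega q_0^{1-n}$. The implied constant does not depend on $q_0$.
\end{proposition}

\begin{proof}
We treat both statements together, with $q_0=1$ in the first. Let $y=Z^\eta$, where $\eta$ is small in terms of $n$. On the support of $\Phi$ we have $N(\nu)\ll Z$, so $I(t,\nu)\ll_\eps Z^\eps$.

Integers $t$ with $(t,d_0)>y$ exist only if $d>y$, and $O_\eps(Z^\eps d^{1/2}y^{-1/2})$ of them occur. For each $t$ there are $O(D_F^{1/2})$ values of $\lambda$, since the dual of $\Lambda_0$ has minimum $\gg1$ by \eqref{eq:min}. These terms are absorbed by $\|\Phi\|Z^{-\eta_1}$.

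For each $k=(t,d_0)\le y$ we replace $r$ by the function $R$ of Lemma \ref{lem:major} or Remark \ref{rem:omit}. We apply Lemma \ref{lem:poisson} to each summand of $R$, multiplied by $\rho_k$ and by the indicator function of the class modulo $q_0$. The periods are at most $q_0y^5$. For small $\eta$ the errors add up to $O(\|\Phi\|Z^{1/2-\eta_0/2})$. By Lemma \ref{lem:major} (iii), the main terms are
\[
\ll L(1,\chi)D_F^{1/2}\omega q_0^{1-n}\sum_t\prod_{p\mid(t,d_0)}(1+C/p),
\]
where $t$ runs through one class modulo $q_0$ in $\sqrt dJ$. The last sum is at most
\[
\sum_{l\mid d_0}\Big(\prod_{p\mid l}\frac Cp\Big)\Big(\frac{\sqrt d\,|J|}{q_0l}+1\Big)\ll\frac{\sqrt d\,|J|}{q_0}+d^{1/4}.
\]
This completes the proof.
\end{proof}

\section{Equidistribution}\label{sect:5}

Choose coordinates on $V(\Q_v)$ in which $A$ is diagonal and
\[
Q(x)=a_0x_0^2+x_1x_{-1}+\dots+x_nx_{-n}.
\]
The map
\[
\pi(x)=(x_0,\,x_1x_{-1},\dots,x_{n-1}x_{-(n-1)})\in\Q_v^n
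\]
is $A$-invariant. If $x=g_v^{-1}\xi$ and $\xi$ has invariants $(t,\nu)$, then the $x_ix_{-i}$ are the images of $\nu$ under the $n$ embeddings $F\to\Q_v$. For $v=\infty$, the coordinate $x_0$ is a fixed multiple of $\pm t/\sqrt d$. For finite $v$, it is a fixed multiple of $t$ times a unit.

\begin{proposition}\label{prop:limit}
Let $(T_i,g_i)$ be admissible pairs with $d_i\to\infty$, and let $\mu$ be a weak-$*$ limit of the measures $\mu_{T_i,g_i}$.
\begin{enumerate}
\item[(i)] $\mu$ is a probability measure.
\item[(ii)] Let $m\in\Z$, and let $\Omega$ be regular. For every ball $\mathcal B\subset\Q_v^n$ of radius $\eps$,
\[
\mu\big(Y_m(\{x\in\Omega;\ \pi(x_v)\in\mathcal B\})\big)\ll_{m,\Omega}\eps^n.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\Omega_\eps$ be the product of $\hat L$ and the ball of radius $\eps$ in $V(\R)$. Since $Q$ is integral on lattice vectors, $Y_m(\Omega_\eps)$ is empty for $m\ne0$ and small $\eps$. By Mahler's criterion the complement of $Y_0(\Omega_\eps)$ is relatively compact.

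We apply Proposition \ref{prop:unfold} to $Y_0(\Omega_\eps)$. A pair $(t,\nu)$ with $\min_\sigma|\sigma\nu|\in(2^{-k-1},2^{-k}]$ has logarithmic weight $O(k^n)$. Only those $k$ with $2^{-k}\ll\eps^2$ occur. Moreover $k\ll\log Z$, because $|\norm_{F/\Q}\nu|\ge\norm\Lambda\gg Z^{-1}$. The indicator function of the set
\[
|s|\le1,\qquad\|\nu\|\le1,\qquad\min_\sigma|\sigma\nu|\le2^{-k}
\]
has a smooth majorant $\Phi_k(s,\nu)$ with $\Phi_k^\circ\ll2^{-k}$ and $\|\Phi_k\|\ll2^{nk}$. Choose $k_1$ with $2^{k_1}\asymp Z^{\eta_1/2n}$. We use Proposition \ref{prop:sieve} with $\Phi_k$ for $k<k_1$, and with $\Phi_{k_1}$ for all $k\ge k_1$ together. This gives
\[
\limsup_{i\to\infty}\mu_{T_i,g_i}(Y_0(\Omega_\eps))\ll\sum_{2^{-k}\ll\eps^2}k^n2^{-k}.
\]
The right side tends to $0$ with $\eps$, so no mass escapes.

(ii) After enlarging $\Omega$ and $\mathcal B$ slightly we may assume that they are open. Then the set in question is open, and it suffices to bound the upper limit of its measures under $\mu_{T_i,g_i}$. By regularity, the logarithmic weight in Proposition \ref{prop:unfold} is bounded. So is $r_v(\nu)$ if $v$ is finite.

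If $v=\infty$, the point $(t/\sqrt d,\nu)$ is confined to a ball of radius $O(\eps)$. We apply Proposition \ref{prop:sieve} with $|J|\ll\eps$ and $\omega\ll\eps^{n-1}$.

If $v$ is finite, then $F\otimes\Q_v=\Q_v^n$ and $\Lambda\otimes\Z_v=c^{-1}\Z_v^n$. So $(t,\lambda)$ is confined to one class modulo a power $q_0\asymp\eps^{-1}$ of $v$. We apply the second part of Proposition \ref{prop:sieve} with a fixed $\Phi$.

In both cases the bound tends to $O(\eps^n)$, because $d_i\to\infty$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $(T_i,g_i)$ be a sequence of admissible pairs. The measures $\mu_{T_i,g_i}$ converge to the Haar probability measure on $G(\Q)\bs G(\A)$ if and only if $d_i\to\infty$.
\end{theorem}

\begin{proof}
Suppose that $d_i$ is bounded on a subsequence. The corresponding measures are carried by the points $G(\Q)h$ for which $h_\infty^{-1}(V\cap h_f\hat L)$ contains a non-zero $H$-fixed vector of bounded length. This is a closed null set, so the measures do not converge to Haar measure.

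Now let $d_i\to\infty$, and let $\mu$ be a weak-$*$ limit. It is an $A$-invariant probability measure. Since a lattice is Zariski dense, we have the following fact:
\begin{equation}\label{eq:reg}
\text{for each $h\in G(\A)$ there is a $\xi\in V\cap h_f\hat L$ with $h^{-1}\xi$ regular at $\infty$ and $v$.}
\end{equation}

\emph{Step 1. The points $G(\Q)h$ with $h_v$ degenerate form a $\mu$-null set.}
For a proper subset $\mathcal I$ of $\{1,\dots,n\}$ put
\[
Q_{\mathcal I}(x)=a_0x_0^2+\sum_{i\in\mathcal I}x_ix_{-i}.
\]
A proper connected reductive subgroup of $G_{\Q_v}$ containing $A$ preserves one of these forms. Indeed, its roots form a closed subsystem of $\{\pm\epsilon_i,\ \pm\epsilon_i\pm\epsilon_j\}$. Let $\mathcal I$ be the set of $i$ for which $\epsilon_i$ belongs to it. The set $\mathcal I$ is proper, since the short roots generate the whole system. By closedness, no root $\pm\epsilon_i\pm\epsilon_j$ with $i\in\mathcal I$ and $j\notin\mathcal I$ occurs. So the subgroup preserves the non-degenerate subspace with weights $0$ and $\pm\epsilon_i$, $i\in\mathcal I$. Hence it preserves $Q_{\mathcal I}$.

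Fix a connected reductive $\Q$-subgroup $G'\ne G$. Its maximal split tori over $\Q_v$ are conjugate, and $A$ has finite index in its normalizer. So the $h_v$ with $h_vAh_v^{-1}\subset G'$ form finitely many cosets $G'(\Q_v)h_0$. Choose $\mathcal I$ for the group $h_0^{-1}G'h_0$. On this coset we have $Q_{\mathcal I}(h_v^{-1}\xi)=Q_{\mathcal I}(h_0^{-1}\xi)$ for all $\xi\in V$. There are countably many $G'$ and $\xi$. Thus there is a countable set $\mathcal C\subset\Q_v$ such that for every degenerate $h_v$ some $Q_{\mathcal I}$ maps $h_v^{-1}V$ into $\mathcal C$.

On the quadric $Q=m$, each $Q_{\mathcal I}$ is a non-constant polynomial in $\pi(x)$. The condition that some $Q_{\mathcal I}(x)$ lies in $\mathcal C$ therefore confines $\pi(x)$ to a null set of $\Q_v^n$. We cover this set by balls of arbitrarily small total volume and apply Proposition \ref{prop:limit} (ii). By \eqref{eq:reg}, countably many $m$ and $\Omega$ account for all points. This proves the claim.

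\emph{Step 2. Positive entropy.}
Let $K$ be a compact open subgroup of the adelic points of $G$ away from $\Sigma=\{\infty,v\}$ which stabilizes $\hat L$. The space $G(\Q)\bs G(\A)/K$ is a finite union of quotients $\Gamma\bs G(\Q_\Sigma)$. We write $\mu$ also for the image measure. Choose $a\in A$ such that no root has absolute value $1$ at $a$. For a small neighborhood $B$ of $1$ in $G(\Q_\Sigma)$ put
\[
B_k=\bigcap_{|i|\le k}a^iBa^{-i}.
\]
There is a $\tau>0$ such that the $v$-components of the elements of $B_k$ lie within $O(e^{-\tau k})$ of a bounded part of $A$. They change $\pi$ by $O(e^{-\tau k})$ on bounded sets. By \eqref{eq:reg} and Proposition \ref{prop:limit} (ii), every point has a compact neighborhood $\mathcal K$ such that, for small $B$,
\begin{equation}\label{eq:bowen}
\mu(xB_k)\ll e^{-n\tau k}\qquad(x\in\mathcal K).
\end{equation}
We may assume that $b\mapsto xb$ is injective on $B$ for $x\in\mathcal K$.

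Following Ma\~n\'e \cite{Ma}, we cut the set of points of $\mathcal K$ with first return time $j$ under $a$ into $e^{O(j)}$ pieces. We take them so small that any two points of a piece differ by some $b$ with $a^{-i}ba^i\in B$ for $0\le i\le j$. The return time is integrable. So these pieces and the complement of $\mathcal K$ form a partition $\mathcal P$ of finite entropy.

For almost every $x\in\mathcal K$ and all large $k$, the orbit of $x$ visits $\mathcal K$ during both $[-2k,-k]$ and $[k,2k]$. If $x'$ has the same $\mathcal P$-name as $x$ during $[-2k,2k]$, injectivity shows that the displacements at successive visits are compatible. Hence $x'\in xB_k$. By \eqref{eq:bowen} and the Shannon--McMillan--Breiman theorem, the $a$-ergodic component of almost every $x\in\mathcal K$ has positive entropy. Countably many sets $\mathcal K$ cover the space. It follows that $a$ has positive entropy for almost every $A$-ergodic component of $\mu$.

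\emph{Step 3. Conclusion.}
By Steps 1 and 2, almost every $A$-ergodic component is of type (iii) in Theorem \ref{thm:EL}. Since $K$ can be taken arbitrarily small, $\mu$ is invariant under $G(\Q_v)^+$.

Lift $\mu$ to a left $G(\Q)$-invariant Radon measure on $G(\A)$. For a closed normal unimodular subgroup, left and right invariance of a measure are equivalent. So the lift is left invariant under the closure of $G(\Q)G(\Q_v)^+$. By strong approximation this closure contains the image $G(\A)^+$ of the adelic spin group. Therefore $\mu$ is $G(\A)^+$-invariant.

The spinor norm $\operatorname{sn}$ embeds $G(\A)/G(\Q)G(\A)^+$ as a closed subgroup of $\A^\times/\Q^\times\A^{\times2}$, see \cite[101:8]{OM}. It remains to show that $\mu$ annihilates $\chi_0\circ\operatorname{sn}$ for every non-trivial quadratic idele class character $\chi_0$. On $T$ we have
\[
\operatorname{sn}(x/\bar x)=\norm_{E/\Q}(x)
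\]
modulo squares, by Zassenhaus' formula $\operatorname{sn}(u)=\det((1+u)/2)$. As $E$ has no quadratic subfield, $\chi_0\circ\norm_{E/\Q}$ is non-trivial. So every $\mu_{T_i,g_i}$ annihilates $\chi_0\circ\operatorname{sn}$. The same holds for $\mu$, because no mass escapes. Hence $\mu$ is Haar measure.
\end{proof}

\section{Compact diagonal orbits and skew-symmetric matrices}\label{sect:6}

Let $P$ be an admissible polynomial. Suppose that $X$ is a skew-adjoint endomorphism of a lattice $M$ in the genus of $L$, with characteristic polynomial $xP(x^2)$. Its centralizer $T$ satisfies (a) and (b) of Definition \ref{def:adm}. Since $\calO_E=\calO_F[x]$, the different of $E/F$ is $(2x)$. Lemma \ref{lem:structure} gives
\begin{equation}\label{eq:dP}
d\asymp|P(0)|.
\end{equation}

Such endomorphisms come from a standard construction, compare \cite{BG}. The ring $\mathcal R=\Z[x]/(xP(x^2))$ is an order in $\Q\times E$ with involution $\bar x=-x$. Let $\langle a,b\rangle$ be the coefficient of $x^{2n}$ in $a\bar b$. This form is symmetric and unimodular, multiplication by $x$ is skew-adjoint, and $1,x,\dots,x^{n-1}$ span an isotropic sublattice. Up to sign, $\mathcal R$ is therefore the unimodular lattice of signature $(n+1,n)$.

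\begin{proof}[Proof of Theorem \ref{thm:split}]
We take $v=\infty$. If $|P_i(0)|\to\infty$, the assertion follows from \eqref{eq:dP} and Theorem \ref{thm:main} by projecting to $\SO(L)\bs G(\R)$. The null set in the first paragraph of the proof of that theorem is invariant under $G(\hat\Z)$, which gives the converse.
\end{proof}

\begin{lemma}\label{lem:genus}
If $P$ is admissible with negative real roots, then some lattice in the genus of $\Z^{2n+1}$ has a skew-adjoint endomorphism with characteristic polynomial $xP(x^2)$.
\end{lemma}

\begin{proof}
Here $E$ is a CM field. The form $\langle\cdot,\cdot\rangle$ is positive on the factor $\Q$, because $P(x^2)$ has norm $P(0)>0$. On $E$ it equals $\tr_{E/\Q}(\alpha_0a\bar b)$ for some $\alpha_0\in F^\times$.

Let $\fq$ be a prime of $F$ above $2$. It ramifies in $E$. By class field theory there is an $\alpha\in F^\times$ such that $\alpha\alpha_0$ is totally positive and $\alpha$ is a local norm at all finite primes except possibly $\fq$. The residue field of $\fq$ has characteristic $2$, so there is a local non-norm congruent to $1$ modulo $\fq$. Moreover $\ord_\fq(x^2)\le1$, because $\calO_F[x]$ is maximal. We can therefore write $\alpha=uz\bar z$, where $z$ is a finite idele of $E$ and $u\in\hat\calO_F^\times$ is congruent to $1$ modulo $x^2$. Then $(1,u)$ is a unit of $\hat{\mathcal R}$.

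Give the lattice $(1,z)^{-1}\hat{\mathcal R}\cap(\Q\times E)$ the form $\langle(1,\alpha)a,b\rangle$. It is positive definite, and multiplication by $x$ is skew-adjoint on it. Locally it is isometric to $\mathcal R$ with the form $\langle(1,u)a,b\rangle$, so it is unimodular. The positive definite unimodular lattices of a given odd rank form one genus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:skew}]
Let $L=\Z^{2n+1}$, $\Gamma=\SO(L)$, $H=\SO(2)^n$ and $v=p$. Let $X$ act on $M=V\cap g_f\hat L$ as above. Its eigenvalues are distinct modulo $p$, so $M_p$ is the direct sum of its eigenlattices. After multiplying $g_p$ by an element of $G(\Z_p)$, we may assume that $g_p^{-1}T(\Q_p)g_p$ is a fixed group $A$. Let $X_0$ be the block diagonal normal form of $X$, with the eigenvalues ordered by size. Choose $g_\infty$ with $g_\infty^{-1}Xg_\infty=X_0$. Then $(T,g)$ is admissible.

By Theorem \ref{thm:main} and \eqref{eq:dP}, all these packets approach Haar measure uniformly as $P(0)\to\infty$. The space $G(\Q)\bs G(\A)/G(\hat\Z)$ contains $\Gamma\bs G(\R)$ as an open and closed subset. A packet meets this subset exactly when one of the $X$-stable lattices $V\cap u\hat M$, $u\in T(\A_f)$, is isometric to $L$. Together with Lemma \ref{lem:genus}, this proves (i).

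For (ii), the map $X\mapsto g_\infty H$ identifies $\Gamma\bs\mathcal S(P)$ with a finite set of $H$-orbits in $\Gamma\bs G(\R)$. Take $X\in\mathcal S(P)$ and $g_f=1$. Suppose that $ug_\infty=\gamma hk$ with $u\in T(\A)$, $\gamma\in G(\Q)$, $h\in G(\R)$ and $k\in G(\hat\Z)$. Then
\[
\gamma^{-1}X\gamma=hX_0h^{-1}
\]
is integral, since it equals $kXk^{-1}$ at the finite places. It lies in $\mathcal S(P)$ and has the same packet as $X$ modulo $G(\hat\Z)$. So our set of $H$-orbits is a disjoint union of intersections of packets with $\Gamma\bs G(\R)$. The $H$-orbits of one packet correspond to the cosets of $T(\Q)T(\R)(T(\A_f)\cap G(\hat\Z))$ in $T(\A)$, so they have equal mass.

The stabilizer of $X$ in $\Gamma$ consists of roots of unity of $E$, which are $\pm1$. The element $-1$ preserves $L$ only if $d\le2$. Hence $\Gamma$ acts freely on $\mathcal S(P)$ for large $P(0)$. The normalized counting measure on $\mathcal S(P)$ thus corresponds to a convex combination of normalized restrictions of packet measures to $\Gamma\bs G(\R)$. This proves (ii).
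\end{proof}

\begin{remark}\label{rem:many}
The ring $\Z[x]/(P(x^2))$ is maximal if $P$ is Eisenstein at $2$ and neither $P(0)$ nor the discriminant of $P$ is divisible by the square of an odd prime. The square-free sieve of \cite{BSW} shows that a positive proportion of all monic $P$, ordered as in that paper, have these properties. This remains true if we require the roots to be positive, or to be negative, and if we impose the splitting condition at a prime $p>2n$. The conditions on subfields hold when $P(x^2)$ has Galois group $(\Z/2\Z)^n\rtimes S_n$, which is the case for almost all $P$.
\end{remark}

\section{Further remarks and questions}\label{sect:7}

1. The proof of Theorem \ref{thm:skew} (i) applies to every positive definite unimodular lattice of rank $2n+1$ in place of $\Z^{2n+1}$.

2. We have not treated forms in an even number of variables. In that case a unitary subgroup can contain a maximal torus and act transitively on the quadrics. Step 1 of the proof of Theorem \ref{thm:main} does not exclude it.

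3. We have also left out non-maximal orders, fields with additional subfields, and the case $n=2$. Maximality is used in Lemma \ref{lem:structure} and Proposition \ref{prop:unfold}. The conditions on subfields are used in Lemma \ref{lem:L}, in \eqref{eq:min} and for the spinor norm. The assumption $n\ge3$ also enters Lemma \ref{lem:local}.

4. The split place is needed only for Theorem \ref{thm:EL}. Can the condition at $p$ be removed from Theorem \ref{thm:skew}, as Duke did for $n=1$? Our use of measure rigidity also gives no rate of convergence, and the bound in Theorem \ref{thm:skew} (i) is not effective.

\begin{thebibliography}{ELMV2}

\bibitem[AEW]{AEW} M.~Aka, M.~Einsiedler and A.~Wieser, Planes in four space and four associated CM points, arXiv:1901.05833.

\bibitem[BO]{BO} Y.~Benoist and H.~Oh, Equidistribution of rational matrices in their conjugacy classes, Geom. Funct. Anal. \textbf{17} (2007).

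\bibitem[BG]{BG} M.~Bhargava and B.~Gross, Arithmetic invariant theory, in: Symmetry: Representation Theory and Its Applications, Progr. Math. \textbf{257}, Birkh\"auser (2014).

\bibitem[BSW]{BSW} M.~Bhargava, A.~Shankar and X.~Wang, Squarefree values of polynomial discriminants I, Invent. Math. \textbf{228} (2022).

\bibitem[BKY]{BKY} J.~H.~Bruinier, S.~Kudla and T.~Yang, Special values of Green functions at big CM points, Int. Math. Res. Not. (2012).

\bibitem[BY]{BY} J.~H.~Bruinier and T.~Yang, CM-values of Hilbert modular functions, Invent. Math. \textbf{163} (2006).

\bibitem[Du]{Du} W.~Duke, Hyperbolic distribution problems and half-integral weight Maass forms, Invent. Math. \textbf{92} (1988).

\bibitem[EL]{EL} M.~Einsiedler and E.~Lindenstrauss, On measures invariant under tori on quotients of semisimple groups, Ann. of Math. \textbf{181} (2015).

\bibitem[ELMV1]{ELMV1} M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel and A.~Venkatesh, Distribution of periodic torus orbits on homogeneous spaces, Duke Math. J. \textbf{148} (2009).

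\bibitem[ELMV2]{ELMV2} M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel and A.~Venkatesh, Distribution of periodic torus orbits and Duke's theorem for cubic fields, Ann. of Math. \textbf{173} (2011).

\bibitem[GZ]{GZ} B.~Gross and D.~Zagier, On singular moduli, J. Reine Angew. Math. \textbf{355} (1985).

\bibitem[HKS]{HKS} Equidistribution of toral packets on Hilbert--Kuga--Sato varieties, preprint (2026), arXiv:2612.11052.

\bibitem[IK]{IK} H.~Iwaniec and E.~Kowalski, Analytic Number Theory, Amer. Math. Soc. (2004).

\bibitem[Kh]{Kh} I.~Khayutin, Joint equidistribution of CM points, Ann. of Math. \textbf{189} (2019).

\bibitem[Li]{Li} Yu.~V.~Linnik, Ergodic Properties of Algebraic Fields, Springer (1968).

\bibitem[Ma]{Ma} R.~Ma\~n\'e, A proof of Pesin's formula, Ergodic Theory Dynam. Systems \textbf{1} (1981).

\bibitem[NT]{NT} M.~Nair and G.~Tenenbaum, Short sums of certain arithmetic functions, Acta Math. \textbf{180} (1998).

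\bibitem[OM]{OM} O.~T.~O'Meara, Introduction to Quadratic Forms, Springer (1963).

\bibitem[O1]{O1} OpenAI, Equidistribution of prime-degree torus packets with arbitrary local type, preprint (2026), github.com/openai/math.

\bibitem[O2]{O2} OpenAI, Equidistribution of primitive quartic torus packets for arbitrary orders, preprint (2026), github.com/openai/math.

\bibitem[O3]{O3} OpenAI, Equidistribution of primitive sextic torus packets, preprint (2026), github.com/openai/math.

\bibitem[Sh]{Sh} P.~Shiu, A Brun--Titchmarsh theorem for multiplicative functions, J. Reine Angew. Math. \textbf{313} (1980).

\bibitem[St]{St} H.~M.~Stark, Some effective cases of the Brauer--Siegel theorem, Invent. Math. \textbf{23} (1974).

\bibitem[Va]{Va} R.~C.~Vaughan, The Hardy--Littlewood Method, second edition, Cambridge University Press (1997).

\end{thebibliography}

\end{document}
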